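# Finite generation and orbifold regularity for the thirteen hypergeometric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lei proved the Yamaguchi–Yau finite generation conjecture for the Calabi–Yau hypersurfaces of degrees 6, 8 and 10. We prove it for all thirteen smooth Calabi–Yau threefold complete intersections in weighted projective spaces. We also sharpen it by a lower bound on the weights of the monomials that occur. For hypersurfaces, this bound gives orbifold regularity in every genus. The proof replaces mixed-spin-P fields by ordinary stable maps to a family of smooth orbifolds.

## 1. Results

### 1.1 Setting

Let $Z=\{W_1=\dots=W_r=0\}\subset\mathbb P(a_1,\dots,a_{r+4})$ be a quasi-smooth complete intersection avoiding the orbifold locus. Its degrees $k=k_1\le\dots\le k_r$ and its weights are taken from this list.

| degrees | weights | $\alpha_0,\alpha_1$ | degrees | weights | $\alpha_0,\alpha_1$ |
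|---|---|---|---|---|---|
| 5 | $1^5$ | 1/5, 2/5 | 4,4 | $1^4,2^2$ | 1/4, 1/4 |
| 6 | $1^4,2$ | 1/6, 1/3 | 2,6 | $1^5,3$ | 1/6, 1/2 |
| 8 | $1^4,4$ | 1/8, 3/8 | 4,6 | $1^3,2^2,3$ | 1/6, 1/4 |
| 10 | $1^3,2,5$ | 1/10, 3/10 | 6,6 | $1^2,2^2,3^2$ | 1/6, 1/6 |
| 3,3 | $1^6$ | 1/3, 1/3 | 2,2,3 | $1^7$ | 1/3, 1/2 |
| 2,4 | $1^6$ | 1/4, 1/2 | 2,2,2,2 | $1^8$ | 1/2, 1/2 |
| 3,4 | $1^5,2$ | 1/4, 1/3 | | | |

Put $\alpha_2=1-\alpha_1$ and $\alpha_3=1-\alpha_0$. In every case $\alpha_0\le 1/k\le\alpha_1$. We have $\alpha_0=1/k$ if $r=1$, and $\alpha_1=1/k$ if $r\ge2$. As multisets,
$$\bigsqcup_j\tfrac1{k_j}\mathbb Z\ \sqcup\ \mathbb Z^{\sqcup4}=\bigsqcup_i\tfrac1{a_i}\mathbb Z\ \sqcup\ \bigsqcup_l(\mathbb Z-\alpha_l).\tag{1}$$

Let $H$ be the hyperplane class, $\kappa=\int_ZH^3$, $\mu=\prod k_j^{k_j}/\prod a_i^{a_i}$ and $D=q\,d/dq$. Define
$$I=\sum_{d\ge0}q^d\frac{\prod_j\prod_{m=1}^{k_jd}(k_jH+mz)}{\prod_i\prod_{m=1}^{a_id}(a_iH+mz)}=I_0+I_1\frac Hz+\cdots,$$
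$$I_{11}=1+D\frac{I_1}{I_0},\qquad A=\frac{DI_{11}}{I_{11}},\qquad B_m=\frac{D^mI_0}{I_0},\qquad Y=\frac1{1-\mu q}.$$
Let $F_g(Q)=\sum N_{g,d}Q^d$ be the Gromov–Witten potential of $Z$, with the usual logarithmic terms added for $g\le1$. For $2g-2+n>0$ put
$$P_{g,n}=\frac{(\kappa Y)^{g-1}I_{11}^n}{I_0^{2g-2}}\Big(Q\frac d{dQ}\Big)^nF_g\Big|_{Q=qe^{I_1/I_0}}.$$
The *finite generation conjecture* [YY, HKQ] states that $P_{g,n}\in\mathscr R:=\mathbb Q[A,B_1,B_2,B_3,Y]$.

### 1.2 Previous results

- For the quintic, Chang–Guo–Li proved finite generation and the BCOV Feynman rule [CGL1, CGL2]. Guo–Janda–Ruan obtained finite generation, the anomaly equations and orbifold regularity from a localization formula for log GLSM [GJR].
- For the hypersurfaces of degrees 6, 8 and 10, Lei proved finite generation [L1], and then the Feynman rule and anomaly equations [L2].
- For all four hypersurfaces, Chang–Guo–You–Zhang proved the conifold gap in September 2026 [CGYZ]. They describe the complete intersection case as work in progress.
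- For complete intersections in ordinary projective space, genus one is due to Popa [Po].

### 1.3 New results

The ring $\mathscr R$ is also generated by $Y$ and
$$\mathcal A=A+2B_1+\alpha_0+\alpha_1,\qquad \mathcal B_i=\frac{(D+\alpha_0)\cdots(D+\alpha_{i-1})I_0}{I_0}\quad(i=1,2,3).$$
Give these generators the weights
$$\operatorname{wt}Y=1,\qquad\operatorname{wt}\mathcal A=\alpha_2-\alpha_1,\qquad\operatorname{wt}\mathcal B_i=\alpha_i-\alpha_0.$$
Let $\mathscr R^{\ge w}$ be the $\mathbb Q$-span of the monomials of weight at least $w$.

**Theorem 1.** For each of the thirteen threefolds and all $2g-2+n>0$,
$$P_{g,n}\in\mathscr R^{\ge w},\qquad w=(g-1)\Big(1-\frac2k\Big)+n\Big(\alpha_1-\frac1k\Big).$$

For example, for hypersurfaces $P_{1,1}$ can have no constant term. Indeed, Lei's genus one formula becomes $P_{1,1}=-\frac12\mathcal A+(\frac{\chi(Z)}{24}-1)\mathcal B_1+\frac1{12}Y$.

When $\alpha_0<\alpha_1$, let $\omega_i=q^{-\alpha_i}(1+O(q^{-1}))$, for $i=0,1$, be the Frobenius solutions of the Picard–Fuchs equation at infinity. Put $\sigma=\omega_1/\omega_0$. The *orbifold expansion* $F_g^{\rm orb}$ is obtained from $I_0^{2g-2}(\kappa Y)^{1-g}P_{g,0}$ by replacing $I_0,I_{11}$ with $\omega_0,D\sigma$.

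**Corollary 2.** Let $g\ge2$.

(a) For all thirteen threefolds the five generators are algebraically independent, and
$$-\partial_AP_{g,0}=\tfrac12\Big(P_{g-1,2}+\sum_{h=1}^{g-1}P_{h,1}P_{g-h,1}\Big).$$

(b) (Orbifold regularity.) For the four hypersurfaces, $F_g^{\rm orb}$ is holomorphic in $q^{-1/k}$ at $q=\infty$. If $r\ge2$ and $\alpha_0<\alpha_1$, then $F_g^{\rm orb}=O(\sigma^{2-2g})$.

(c) For the four hypersurfaces, $F_g$ is determined by the lower genus potentials and the invariants $N_{g,d}$ with $1\le d\le(2g-2)/k$.

To my knowledge, the following are new:

- finite generation, the anomaly equation and the weight bound for the nine threefolds with $r\ge2$;
- the weight bound and orbifold regularity for Lei's three hypersurfaces.

For these three hypersurfaces, [L2] and [CGYZ] leave $g-1$ unknown invariants in genus $g$. Part (c) leaves $\lfloor(2g-2)/k\rfloor$. For the quintic, the proof is independent of log GLSM. I do not prove the conifold gap for $r\ge2$, and I do not identify $F_g^{\rm orb}$ with an FJRW potential.

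The strategy of combining a dimension bound on a large master space with an $R$-matrix is due to Chang–Guo–Li [CGL1]. Fan–Lee [FL] used stable maps to a different master space. The new ingredients are the spaces of §3 and the argument of §6, which isolates $Z$ without computing the contributions of the other fixed loci.

## 2. A Feynman rule with a degree bound

### 2.1 Conventions

We work over the field of Puiseux series in $q$. Let $\mathcal O$ be the subring generated over $\mathbb C$ by $Y$ and the rational powers of $q$. Let $\mathcal O_s\subset\mathcal O$ consist of the functions that are $O(q^s)$ as $q\to\infty$. Then $\mathcal O_s\mathcal O_{s'}\subset\mathcal O_{s+s'}$, $D\mathcal O_s\subset\mathcal O_s$, and $qY$ is a unit of $\mathcal O_0$.

Let $V,V'$ be super vector spaces with nondegenerate pairings. Write $\eta_V^{-1}=\sum\phi_a\otimes\phi^a$ for the inverse pairing. For an even series $R\in\operatorname{Hom}(V',V)[[z]]$, put $R^\dagger(z)=R(-z)^*$. Call $R$ *symplectic* if $R^\dagger=R^{-1}$.

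Given symplectic $R$ and symmetric maps $\Omega_{g,n}:V^{\otimes n}\to H^*(\overline{\mathcal M}_{g,n})$, define $R^\sharp\Omega$ on $V'$ by the usual sum over stable graphs. Vertices carry $\Omega$, legs carry $R(\psi)$, and edges carry
$$\frac{\eta_V^{-1}-(R(\psi)\otimes R(\psi'))\eta_{V'}^{-1}}{\psi+\psi'}.$$
This is Givental's action of $R^{-1}$ without translation. It satisfies $(R_1R_2)^\sharp=R_2^\sharp R_1^\sharp$. If $\Omega$ is a cohomological field theory (CohFT) with a flat unit fixed by $R$, then so is $R^\sharp\Omega$ [PPZ, §2].

In a genus zero Gromov–Witten theory, the fundamental solution
$$L(z)\gamma=\gamma+\sum_a\Big\langle\gamma,\frac{\phi_a}{z-\psi}\Big\rangle\phi^a$$
satisfies $L^\dagger=L^{-1}$ and
$$\sum_{a,b}\Big\langle\frac{\phi_a}{-z-\psi},\frac{\phi_b}{-z'-\psi}\Big\rangle\phi^a\otimes\phi^b=\frac{\eta^{-1}-(L(-z)\otimes L(-z'))\eta^{-1}}{z+z'},\tag{2}$$
$$\widehat h:=h(z)+\sum_a\Big\langle h(\psi),\frac{\phi_a}{-z-\psi}\Big\rangle\phi^a=L(-z)\big[L(-z)^{-1}h(z)\big]_+.\tag{3}$$
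Here $h$ is a power series, and $[\ ]_+$ keeps the nonnegative powers of $z$. These identities also hold at any point of the big phase space, that is, with arbitrarily many extra descendant insertions [G2].

### 2.2 A frame for the genus zero theory of $Z$

Let $L^Z$ and $\star$ be the fundamental solution and quantum product of $Z$ at the point $(I_1/I_0)H$. Put
$$\theta=H+zD,\qquad\varphi_i=(I_{11}H\star)^iI_0\quad(0\le i\le3).$$
The mirror theorem (see [Zh] for this generality) and the divisor equation give
$$L^Z\varphi_0=I,\qquad\theta L^Z=L^Z(zD+I_{11}H\star).\tag{4}$$
Let $E_i=\prod_{l<i}(\theta+\alpha_lz)\,I$ for $0\le i\le4$, and let $\delta=\alpha_0^2+\alpha_1^2$. By (1), the Picard–Fuchs equation is $\theta^4I=\mu qE_4$. Expanding $\theta^4$ gives
$$E_4=-Y\sum_{i\le3}c_iz^{4-i}E_i,\qquad c_i\in\mathbb Q,\quad c_3=-2,\quad c_2=1+\alpha_0-\alpha_1+\delta.\tag{5}$$
Define $U(z)$ to be the identity on $H^3(Z)$, and on even classes by
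$$L^ZU\varphi_i=E_i\quad(i\le2),\qquad L^ZU\varphi_3=E_3-zYE_2+\delta z^2YE_1.$$

**Lemma 3.** We have $(\varphi_i,\varphi_j)=\kappa Y$ if $i+j=3$, and $0$ otherwise. The operator $U$ is symplectic, and in the basis $\varphi_i$ it is
$$U=\begin{pmatrix}1&z\mathcal B_1&z^2\mathcal B_2&z^3(\mathcal B_3-Y\mathcal B_2+\delta Y\mathcal B_1)\\0&1&z\mathcal A&z^2(\mathcal A\mathcal B_1-\mathcal B_2)\\0&0&1&z\mathcal B_1\\0&0&0&1\end{pmatrix}.$$
In particular, $U_{ij}\in z^{j-i}\mathscr R^{\ge\alpha_j-\alpha_i}$.

*Proof.* Put $g_{ij}=(E_i(-z),E_j(z))$. By (4), it is a polynomial in $z$, homogeneous of degree $i+j-3$. So it vanishes for $i+j<3$, and $g_{22}=0$ by parity. Differentiation gives
$$z(D+\alpha_i+\alpha_j)g_{ij}=g_{i,j+1}-g_{i+1,j}.$$
The case $(0,2)$ gives $g_{03}=g_{12}=:y$. The cases $(0,3)$ and $(1,2)$, with (5), give $Dy=(Y-1)y$ and $g_{13}=zYy$. Hence $y=\kappa Y$. The case $(1,3)$ then gives $g_{23}=-\delta z^2Yy$.

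Thus $L^ZU\varphi_3$ is orthogonal to $E_1$ and $E_2$. It is orthogonal to itself by parity. This proves the first two assertions.

The first three columns and the first row of $U$ follow from (4). The symplectic condition determines the other two entries. ∎

Let $\mathcal L$ be the $\mathcal O_0[z]$-module spanned by the four series $q^{\alpha_i}E_i$, $0\le i\le3$. The series $q^{\alpha_i}L^ZU\varphi_i$ also form a basis of $\mathcal L$. By (5) and the identity $\theta(q^{\alpha_i}E_i)=q^{\alpha_i}E_{i+1}$,
$$qE_4\in\mathcal L,\qquad\theta\mathcal L\subset\mathcal L.\tag{6}$$

### 2.3 The Feynman rule and its consequences

Let $\Omega^Z$ be the Gromov–Witten CohFT of $Z$. Put
$$\Lambda_{g,n}=I_0^{-(2g-2+n)}\,\Omega^Z_{g,n}\big|_{Q=qe^{I_1/I_0}},\qquad\Theta=U(-z)^\sharp\Lambda.$$
Both are CohFTs with flat unit $\varphi_0$.

**Theorem 4.** The class $\Theta_{g,n}(\varphi_{i_1},\dots,\varphi_{i_n})$ lies in $H^*(\overline{\mathcal M}_{g,n},\mathbb Q)\otimes\mathbb Q[q,Y]$. As a rational function of $q$, it has degree at most
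$$\frac{2g-2+n}k-\sum_j\alpha_{i_j}.$$

We prove this in §§3–6. First we deduce the results of §1.

*Proof of Theorem 1.* Put $w=g-1+\sum_j\alpha_{i_j}-(2g-2+n)/k$. We show by induction on $3g-3+n$ that
$$(\kappa Y)^{g-1}\Lambda_{g,n}(\varphi_{i_1},\dots,\varphi_{i_n})\in H^*(\overline{\mathcal M}_{g,n},\mathbb Q)\otimes\mathscr R^{\ge w}.\tag{7}$$

Suppose first that some $i_j=0$. If $(g,n-1)$ is stable, the class is a pullback, and the extra insertion changes $w$ by $\alpha_0-1/k\le0$. Otherwise $(g,n)$ is $(0,3)$ or $(1,1)$. The class is then $0$, $1$ or $\chi(Z)$, and $w=\alpha_0-1/k\le0$ when it is nonzero.

Now suppose all $i_j\ge1$. The virtual dimension is $n$, so the class vanishes unless all $i_j=1$. In that case it equals $P_{g,n}[\mathrm{pt}]$, and $w$ is the number in Theorem 1. Note that $w>-1$.

By Theorem 4, $(\kappa Y)^{g-1}\int\Theta_{g,n}(\varphi_1,\dots,\varphi_1)$ is a Laurent polynomial in $Y$ whose exponents are at least $w$. Since $w>-1$, it lies in $\mathscr R^{\ge w}$.

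Expand it as a graph sum. One term is $P_{g,n}$. In every other term, (7) is already known at all vertices. Distribute $(\kappa Y)^{g-1}$ by giving $(\kappa Y)^{g_v-1}$ to each vertex and $\kappa Y$ to each edge. By Lemma 3:

- the coefficient of $\varphi_i\otimes\varphi_j$ on an edge has weight at least $1-\alpha_i-\alpha_j$;
- the coefficient of $\varphi_i$ on a leg has weight at least $\alpha_1-\alpha_i$.

Since $2g_v-2+n_v$ is additive over vertices, the bounds sum to $w$. Hence $P_{g,n}\in\mathscr R^{\ge w}$. ∎

*Proof of Corollary 2.* (a) The Picard–Fuchs equation has differential Galois group $Sp_4$ [BH, Theorem 6.5]. So the entries of the fundamental matrix $(q^HL^Z(1)U(1)\varphi_i)_i$ have transcendence degree 10 over $\mathbb C(q)$. The unipotent triangular symplectic matrix $q^HL^Z(1)$ accounts for at most four of these, and $I_0,I_{11}$ for at most two. Hence $\mathcal A,\mathcal B_1,\mathcal B_2,\mathcal B_3$ are algebraically independent over $\mathbb C(q)$.

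We may therefore replace $A$ by $A+c$ in the identity $\Lambda=(U(-z)^{-1})^\sharp\Theta$, written in the basis $\varphi_i$. This fixes $\Theta$. It changes $U$ to $(1+cze)U$, where $e\varphi_2=\varphi_1$ and $e$ kills the other basis vectors. So $\Lambda$ becomes $(1+cze)^\sharp\Lambda$, whose edge term is $-c\,\varphi_1\otimes\varphi_1/(\kappa Y)$. The coefficient of $c$ is the stated equation.

(b) After the substitution, each of $\mathcal A,\mathcal B_i,Y$ is a convergent power series in $1/q$ without constant term. Each has weight at most 1, so elements of $\mathscr R^{\ge w}$ become $O(q^{-w})$. Theorem 1 gives $F_g^{\rm orb}=O(q^{(2g-2)(1/k-\alpha_0)})$. Both claims follow.

(c) The series $F_g$ equals $I_0^{2g-2}\int\Theta_{g,0}$ plus terms determined by lower genus. The gap theorem [CGYZ] prescribes the polar part at $q=1/\mu$ of the conifold expansion of $F_g$. In that expansion, $I_0$ is replaced by a nonvanishing holomorphic period. So the gap determines the polar part of $\int\Theta_{g,0}$.

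By Theorem 4, the remainder is a polynomial of degree at most $(2g-2)/k$. It is fixed by the $N_{g,d}$ with $0\le d\le(2g-2)/k$, and $N_{g,0}$ is known [FP]. ∎

## 3. The master space

Fix an integer $p\ge3$, and let $N$ be large. Constants in $O(\cdot)$ do not depend on $N$. Take the following coordinates $\xi$. Each has a degree $\nu_\xi$ and a weight $w_\xi$ for a torus $T$ with equivariant parameters $t,w_{e,l}$.

| $\xi$ | range | $\nu_\xi$ | $w_\xi$ |
|---|---|---|---|
| $x_i$ | $1\le i\le r+4$ | $a_i$ | $0$ |
| $u_{b,l}$ | $k_r<b\le k_r+N,\ \ 1\le l\le N^2$ | $b$ | $t$ |
| $v_{c,l}$ | $1\le c\le N+k_r-k,\ \ 2\le l\le N^2+r$ | $-c$ | $-t$ |
| $y_{e,l}$ | $1\le e\le p+2,\ \ 0\le l\le p$ | $-e$ | $w_{e,l}$ |

Put $Q_j=\sum_{b,l}u_{b,l}\,v_{b-k_j,\,l+j}$, which has degree $k_j$ and weight 0. Define
$$M=\big[\{W_j(x)=Q_j(u,v)\text{ for all }j,\ \ (x,u)\ne0\}\big/\mathbb C^*\big].$$
The coordinate $\xi$ is a section of a line bundle with equivariant class $\nu_\xi H+w_\xi$.

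For $f\in\mathbb Q/\mathbb Z$, let $M_f$ be the sector where the coordinates with $\nu_\xi f\notin\mathbb Z$ vanish. Its age is $\sum_\xi\{-\nu_\xi f\}-\sum_j\{-k_jf\}$. Let $\mathbf 1_f$ be its unit class, which is zero if the sector is empty. Write $\mathcal H_M=H^*_{CR,T}(M)$, graded by complex Chen–Ruan degree.

**Lemma 5.**

(a) $M$ is smooth, $\dim M=2N^3+O(N^2)$, and $c_1(M)=KH$ with $K=kN^3+O(N^2)$.

(b) $Z$ is a component of $M^T$. Its normal bundle is the sum of the line bundles of the coordinates $u,v,y$.

(c) Moduli spaces of nonconstant stable maps to $M$ are proper.

(d) $\mathcal H_M$ has an $H_T^*(\mathrm{pt})$-basis consisting of classes $H^i\mathbf 1_f$ and of odd classes pushed forward from $\{u=0\}$. All have degree at most $N^3+O(N^2)$.

(e) The class $\beta_f=\mathbf 1_f\prod_{\nu_\xi<0,\ \nu_\xi f\in\mathbb Z}(\nu_\xi H+w_\xi)$ has degree $N^3+O(N^2)$, uniformly in $f$.

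*Proof.* For $u\neq0$, the linear forms $Q_j(u,\cdot)$ are independent. Indeed, the coefficients of $\sum_j\lambda_jQ_j(u,\cdot)$ are those of the product
$$\Big(\sum_j\lambda_jX_1^{-k_j}X_2^j\Big)\Big(\sum_{b,l}u_{b,l}X_1^bX_2^l\Big),$$
which is nonzero if $\lambda\neq0$. This gives smoothness where $u\ne0$. Where $u=0$, smoothness follows from quasi-smoothness of $Z$. Part (b) holds because the $Q_j$ are quadratic. The dimension is immediate, and
$$K=N^2\sum_{b=k_r+1}^{k_r+N}b-(N^2+r-1)\sum_{c=1}^{N+k_r-k}c+O(1)=kN^3+O(N^2).$$

For (c), note that $M$ is closed in a sum of negative line bundles over the weighted projective space with coordinates $(x,u)$. So $v$ and $y$ vanish on every connected curve mapped nonconstantly to $M$. The moduli space is therefore closed in that of the weighted projective space.

The locus $\{u\ne0\}$ is an iterated affine bundle over the weighted projective space with coordinates $u$. The locus $\{u=0\}$ is a vector bundle over $Z$, of codimension $N^3$. By the Lefschetz theorem and the Gysin sequence, $H_T^*(M)$ has a basis consisting of the $H^i$ with $i\le N^3+3$ and a pushed-forward basis of $H^3(Z)$.

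A twisted sector $M_f$ misses $\{u=0\}$, since $Z$ has no orbifold points. So it is an iterated affine bundle over a weighted projective space. Its cohomology has basis $H^i\mathbf 1_f$, with $i$ less than the number of $u$-coordinates fixed by $f$.

Finally, all but $O(N^2)$ coordinates can be grouped into pairs $(u,v)$ of opposite degrees $b,-b$. Such a pair contributes 1 to the age if $bf\notin\mathbb Z$. Otherwise it contributes one fixed $u$ and one fixed $v$. This proves the estimates in (d) and (e). ∎

The coordinates $y$ serve to cancel the effect of the normal bundle of $Z$.

**Lemma 6.** With $t=1$, there are values $w_{e,l}\in\mathbb C\setminus\mathbb Q$ such that
$$\prod_\xi w_\xi=\prod_\xi w_\xi^{\nu_\xi}=1,\qquad\sum_\xi\nu_\xi^jw_\xi^{-m}=0\quad(1\le m\le p,\ 0\le j\le p+1),\tag{8}$$
where $\xi$ runs over the coordinates $u,v,y$.

*Proof.* For each $m$, the sum conditions form a Vandermonde system for the $p+2$ power sums $\sum_lw_{e,l}^{-m}$. By Newton's identities, these power sums fix the polynomial $\prod_l(X-w_{e,l}^{-1})$ up to its constant term. Thus $\pi_e=\prod_lw_{e,l}\in\mathbb C^*$ remains free. No $w_{e,l}$ is rational if $\pi_e$ avoids a countable set.

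The product conditions read $\pi_2=\pm\prod_{e\ge3}\pi_e^{1-e}$ and $\pi_1=\pm\prod_{e\ge3}\pi_e^{e-2}$. A very general choice of $\pi_3,\dots,\pi_{p+2}$ works. ∎

The fixed locus of $M$ need not be proper, so we enlarge $M$ to obtain a pairing. Take the closure of $M\cap\{y=0\}$ in the projective completion of the $v$-bundle, and resolve it equivariantly. Let $\overline M\supset M$ be the total space of the $y$-bundle over the result.

We use only those stable maps to $\overline M$ that are constant or have image in $M$. By Lemma 5(c), they form open and closed substacks. These are compatible with gluing, cutting and forgetting points, so the standard identities hold.

All localization denominators are nonzero rational multiples of $t$, or lie in $w_{e,l}+\mathbb Qt$. We may therefore specialize the parameters as in Lemma 6. We obtain a CohFT $\Omega$ on a finite-dimensional space $\mathcal H$ with a pairing independent of $q$. Let $L$ be its fundamental solution. Since the evaluation maps of $M$ are proper, $L$ is also defined on $\mathcal H_M$, compatibly with restriction and specialization.

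**Lemma 7.** For fixed $(h,m)$, the map $\Omega_{h,m}$ has coefficients in $\mathcal O_s$, where $s=(2h-2+m)/k+O(1/N)$.

*Proof.* For $d>0$, the coefficient of $q^d$ depends only on the restrictions of the insertions to $M$. Evaluate it on basis elements $\gamma_i$ of $\mathcal H_M$, before specializing. By properness, the result is polynomial in the equivariant parameters. Its total degree is
$$(h-1)\dim M+\sum_i\deg\gamma_i-Kd\le(2h-2+m)N^3+O(N^2)-Kd.$$
It vanishes when this is negative. ∎

## 4. The fundamental solution along $Z$

For $H^*(Z)$-valued series expanded at $z=0$, write $\equiv$ for equality modulo terms $H^az^b$ with $a+b>p$.

**Proposition 8.** We have $(L1)|_Z\equiv I$, and $(L\gamma)|_Z=\gamma|_Z$ for odd $\gamma$. There is $\varepsilon=O(1/N)$ such that, for every even $\gamma\in\mathcal H$, the series $(L\gamma)|_Z$ is congruent to an element of $q^\varepsilon\mathcal L$.

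*Proof.* In Steps 1–3 we work in $\mathcal H_M$, expand at $z=\infty$, and set $\deg z=1$ and $\deg q=K$. For each $f\in(-1,0]$ with $M_f\neq\emptyset$, define
$$\mathcal I_f=\sum_{d\ge f}q^{d-f}\frac{\prod_\xi C_{f,d}(\nu_\xi,w_\xi)}{\prod_jC_{f,d}(k_j,0)}\mathbf 1_d,\qquad C_{f,d}(\nu,w)=\frac{\prod_{l\ge\nu d}\big(\nu(H+dz)+w-lz\big)}{\prod_{l\ge\nu f}\big(\nu(H+dz)+w-lz\big)}.$$
Here $d\in\mathbb Q$ and $l\in\mathbb Z$, and common factors are cancelled.

The series $\mathcal I_f$ is homogeneous with leading term $\mathbf 1_f$. For $d>f$, each coordinate with $\nu<0$ and $\nu d\in\mathbb Z$ contributes the factor with $l=\nu d$. Therefore
$$\text{the term of }\mathcal I_f\text{ with index }d>f\text{ is divisible by }\beta_d.\tag{9}$$
In particular, Lemma 5(e) and homogeneity give $\mathcal I_0=1+O(z^{-2})$.

**Step 1: $\mathcal I_0=L1$, and $L^{-1}\mathcal I_f$ has no negative powers of $z$.**

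We use Zhou's theorem [Zh, Theorem 1.12.2 and §1.5]. It applies to a GIT quotient of an affine local complete intersection variety whose semistable locus is smooth and stable. It states that the quasimap $I$-function $\mathbb I$ satisfies
$$z\mathbb I=z+\mathbf t(-z)+\sum_{m,a}\frac1{m!}\Big\langle\frac{\phi_a}{z-\psi},\mathbf t(\psi)^m\Big\rangle_0\phi^a,\qquad\mathbf t(-z)=[z\mathbb I-z]_+.\tag{10}$$
For a nonproper target, the sum over $a$ means pushforward along evaluation. The equivariant form follows by applying the theorem to Borel approximations built from the affine quadrics $\{\sum s_is_i'=1\}$, on which $\mathbb C^*$ acts freely with weights $(1,-1)$.

To reach $\mathbf 1_f$ for $f\ne0$, we use an extended presentation of $M$ (compare [SW]). Add a coordinate $\zeta$ and a second $\mathbb C^*$. Give $\xi$ the bidegree $(\nu_\xi,-\lceil\nu_\xi f\rceil)$ and $\zeta$ the bidegree $(0,1)$. Homogenize the $j$-th equation to bidegree $(k_j,-\lceil k_jf\rceil)$. This uses nonnegative powers of $\zeta$, since the ceiling function is subadditive. For the character $(1,1)$, the semistable locus is $\{\zeta\ne0,\ (x,u)\neq0\}$, and the quotient is $M$.

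We check that the affine scheme is a complete intersection variety. Choose a degree $b$ of the $u$-coordinates with $bf\in\mathbb Z$. The monomials $u_{b,l}v_{b-k_j,l+j}$ acquire no power of $\zeta$. Consider the quadratic parts in $(u,v)$ of the equations at $\zeta=0$. On the linear subspace where all other $u$ vanish, they cut out codimension $r$, by the independence shown in Lemma 5. So they form a regular sequence.

These quadrics are the leading forms of the equations at $\zeta=0$ when $u,v$ are given large degree. Hence the part of our scheme in $\{\zeta=0\}$ has codimension $r+1$. The part in $\{u=0\}$ also has codimension greater than $r$. The rest is smooth and irreducible of codimension $r$, which proves the claim.

Record a quasimap class of bidegree $(d,m)$ by $q^{d-mf}s^m$. The contributing classes have $m\in\mathbb Z_{\ge0}$ and $d\ge mf$. For $m\le1$, each equation has degree $k_jd-m\lceil k_jf\rceil>-1$, so it contributes no $H^1$. The $I$-function in these classes is thus the toric one times the usual Euler factors of the equations [CCK, §5; We].

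Explicitly, a coordinate with class $\lambda$ and degree $e$ on the curve contributes
$$\prod_{j\le0}(\lambda+jz)\Big/\prod_{j\le e}(\lambda+jz),\qquad j\in e+\mathbb Z,$$
and an equation contributes the reciprocal expression. Substituting $j=\nu d-l$ gives
$$\mathbb I=\mathcal I_0+sz^{-1}\mathcal I_f+O(s^2).$$
Since $\mathcal I_0=1+O(z^{-2})$, we have $\mathbf t=O(s)$. The $s^0$ term of (10) and the string equation give $\mathcal I_0=L1$. The $s^1$ term and (3) give the second claim.

**Step 2: expressing $L$ through the $\mathcal I_f$.**

Define an operator $\mathbf I$ on the even basis of Lemma 5(d) by $\mathbf I(H^i\mathbf 1_f)=\theta^i\mathcal I_f$. By Step 1 and the divisor equation, $L^{-1}\mathbf I$ has no negative powers of $z$. It is homogeneous of degree zero and equals the identity at $q=0$. Its inverse $\Xi$ has the same three properties.

Since $\mathbf I\,\Xi=L=1+O(z^{-1})$, we get
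$$\Xi=1-\big[(\mathbf I-1)\Xi\big]_+.$$
By (9) and Lemma 5(e), every nonzero coefficient of $(\Xi-1)\gamma$ has degree at least $N^3-O(N^2)$. For a basis element $\gamma$, the coefficient of $q^ez^m$ has degree
$$\deg\gamma-Ke-m\le N^3+O(N^2)-Ke.$$
So only exponents $e\le\varepsilon=O(1/N)$ occur. Thus $L\gamma$ is a finite linear combination of the series
$$q^ez^m\theta^i\mathcal I_f,\qquad 0\le e\le\varepsilon,\quad m\ge0.\tag{11}$$

**Step 3: odd classes.**

Let $\gamma$ be an odd basis element. Then $H\gamma=0$, since $H^5(Z)=0$. A quantum correction to $H\star\gamma$ is an odd class of degree $\deg\gamma+1-Kd$. Here $d$ is a positive integer, because both markings are untwisted. No odd class has such a small degree. So $\theta L\gamma=0$, which forces $L\gamma=\gamma$.

**Step 4: restriction to $Z$.**

Specialize the parameters and expand at $z=0$. Only integers $d\ge0$ contribute on $Z$. The coordinates $u,v,y$ multiply the $q^d$ term of $I$ by
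$$\prod_\xi w_\xi^{-\nu_\xi d}\cdot\exp\sum_{m\ge1}\frac{(-1)^m}m\sum_\xi w_\xi^{-m}\sum_{j=1}^{\nu_\xi d}(\nu_\xi H+jz)^m,$$
where $\sum_{j=1}^{-e}$ means $-\sum_{j=1-e}^0$. The innermost sum is a polynomial in $\nu_\xi$ of degree at most $m+1$. By (8), the whole factor is $\equiv1$. Hence $\mathcal I_0|_Z\equiv I$.

Next, $C_{f,d}/C_{0,d}$ is a rational function of $H+dz$ and $z$ that does not otherwise depend on $d$. For $u,v,y$ it is regular at the origin, since $w_\xi\neq0$. By (1), the factors from $x$ and the equations combine to a constant times $\prod_{\alpha_l\le-f}(H+dz+\alpha_lz)$. Therefore
$$\mathcal I_f|_Z\equiv q^{-f}G_f(\theta,z)E_i,\qquad i=\#\{l:\alpha_l\le-f\},$$
for a polynomial $G_f$ with constant coefficients.

We have $-f<\alpha_i$ if $i\le3$, and $-f<1$ if $i=4$. By (6), the right side lies in $\mathcal L$. Now apply (11) and (6). ∎

## 5. Localization

This section follows Givental's argument [G1], as adapted to non-isolated fixed loci in [CGT, CGL1].

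Consider the Gromov–Witten theory of $F=\overline M^T$, twisted by the inverse Euler class of its normal bundle. Its state space is $\mathcal H$, with the same pairing. Expand at $z=0$, and put
$$\epsilon(z)=z-[zL(-z)1]_+.$$
Let $\Lambda^F_{g,n}$ be the twisted classes with $m$ extra insertions of $\epsilon(\psi)$, pushed to $\overline{\mathcal M}_{g,n}$ and summed with weights $1/m!$. Let $L^F$ be the fundamental solution with the same extra insertions. Modulo any power of $q$, these sums are finite and $L^F$ is polynomial in $1/z$.

**Proposition 9.** The series $R(z)=L^F(-z)^{-1}L(-z)$ is a symplectic power series in $z$, and $\Omega=R^\sharp\Lambda^F$.

*Proof.* Call a component of a $T$-fixed stable map *moving* if its image is not contained in $F$. Such a component is rational and has at most two special points, with nonzero tangent weights there. A *cluster* is a connected component of the union of the other components.

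A node between a cluster and a moving component has nonzero smoothing weight. It therefore persists throughout the fixed component of the moduli space. In the virtual localization formula [GP], we may cut this node and insert $\eta^{-1}/(-\psi-\psi')$. Here $\psi,\psi'$ are the equivariant cotangent classes of the coarse curves.

Consider a genus zero correlator with an insertion $\phi_a/(-z-\psi)$. If that marking lies on a cluster, then $\psi$ is nilpotent and only negative powers of $z$ occur. If it lies on a moving component, the contribution is regular at $z=0$. So rational trees attached through moving components contribute as follows:

- unmarked tails give $\epsilon(z)$, by the string equation;
- trees carrying one insertion $\gamma$, together with the bare insertion, give $[L(-z)\gamma]_+$;
- unmarked bridges give the part $\mathcal E(z,z')$ of the two-point function (2) that is regular in both variables.

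Now take a fixed map with $2g-2+n>0$. The clusters that survive stabilization are the vertices of a stable graph. The rest of the curve consists of trees of the three kinds above. Hence $\Omega_{g,n}$ is a sum over stable graphs. Vertices carry twisted classes of $F$ with extra insertions $\epsilon$. Legs carry $[L(-\psi)\gamma]_+$, and edges carry $\mathcal E(\psi,\psi')$.

These $\psi$ are descendant classes. Put $S(z)=L^F(-z)^{-1}$. The Kontsevich–Manin comparison [CG, Appendix 2] replaces an insertion $h(\psi)$ at a leg or half-edge by $[Sh]_+$, evaluated at the class $\psi$ of $\overline{\mathcal M}_{g_v,n_v}$. By (3) for the theory of $F$, we have $[Sh]_+=S\widehat h$.

It remains to compute $\widehat h$ for legs and edges. Localize $L(-z)\gamma$, and cut off the cluster containing the output marking, if there is one. This gives
$$L(-z)\gamma=\widehat{[L(-z)\gamma]_+}.$$
So the leg term is $R(z)\gamma$. In particular $R$ is a power series.

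Localize the two-point function (2) of $\overline M$ in the same way. Maps with both markings on one cluster give the two-point function of $F$. The other maps give $\mathcal E$ with the hat applied in both variables. Subtract the two instances of (2) and apply $S(z)\otimes S(z')$. The edge term becomes
$$\frac{\eta^{-1}-(R(z)\otimes R(z'))\eta^{-1}}{z+z'}.$$
Finally, $R$ is symplectic because $L$ and $L^F$ are. ∎

Split off the component $Z$ of $F$:
$$\mathcal H=H^*(Z)\oplus\mathcal H',\qquad\Lambda^F=\Lambda^Z\oplus\Lambda'.$$

**Lemma 10.** On $H^*(Z)$, the pairing is the Poincaré pairing, $L^F=L^Z$, and $\Lambda^Z_{h,m}=\Lambda_{h,m}$ for all $m\le p$.

*Proof.* By (8), the normal bundle of $Z$ has Euler class 1. The twisting class in genus $h$ and degree $d$ is
$$\prod_\xi w_\xi^{-(\nu_\xi d+1-h)}\cdot\exp\sum_{j\ge1}(-1)^j(j-1)!\sum_\xi w_\xi^{-j}\operatorname{ch}_j\big(R\pi_*\mathrm{ev}^*\mathcal O_Z(\nu_\xi)\big).$$
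By Grothendieck–Riemann–Roch, $\operatorname{ch}_j$ is a polynomial in $\nu_\xi$ of degree at most $j+1$. So the twisting class is 1 plus terms of degree greater than $p$. By Proposition 8,
$$\epsilon|_Z=(1-I_0)z+I_1H+(\text{terms of degree}>p+1\text{ in }H,z).$$

With $m$ markings and $m'$ extra markings, the virtual dimension is $m+m'$. Each extra insertion has degree at least 1. So for $m\le p$, both kinds of error term contribute zero.

By the dilaton equation, summing over the insertions $(1-I_0)\psi$ multiplies a class with $j$ other markings by $I_0^{-(2h-2+j)}$. The remaining insertions give the shift by $(I_1/I_0)H$, and the divisor equation finishes the proof. ∎

## 6. Proof of Theorem 4

Assume first that $n\ge1$, and take $p=3g+n$. Vertices of stable graphs of type $(g,n)$ have valence at most $p$. By Lemma 10,
$$\Theta_{g,n}=\big(U(-z)^\sharp\Lambda^Z\big)_{g,n}.$$

Let $G=(U(-z)^{-1}\oplus1)R$. Let $\rho:\mathcal H\to H^*(Z)[[z]]$ be its first component, so that
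$$\rho(-z)\gamma=\big(L^Z(z)U(z)\big)^{-1}\,(L(z)\gamma)|_Z.$$
Use constant bases of $\mathcal H$ and $H^3(Z)$, and use the basis $\widetilde\varphi_i=q^{\alpha_i}\varphi_i$ of $H^{\rm ev}(Z)$. Since $(\widetilde\varphi_i,\widetilde\varphi_{3-i})=\kappa qY$, the pairings and their inverses have entries in $\mathcal O_0$.

The operator $L^ZU$ is homogeneous in $(H,z)$. So the error terms of Proposition 8 affect only powers $z^j$ with $j>p-3$. That proposition gives:

> $(*)$ For $j\le3g-3+n$, the coefficients of $z^j$ in $\rho$ and $\rho^\dagger$ have entries in $\mathcal O_\varepsilon$.

We have no such estimate for the other component of $G$. We replace it by one built from $\rho$ alone.

Since $G$ is symplectic, $\Pi=\rho^\dagger\rho$ equals $G^{-1}\mathrm{pr}_ZG$. It is an idempotent with $\Pi^\dagger=\Pi$. Put $\Pi_0=\Pi(0)$. Following Kato [K, Chapter I, §4.6], set
$$J=\Pi\Pi_0+(1-\Pi)(1-\Pi_0),\qquad\mathsf K=J\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}.$$
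The element $(\Pi-\Pi_0)^2=O(z^2)$ commutes with $\Pi$ and $\Pi_0$. Also $J^\dagger J=1-(\Pi-\Pi_0)^2$ and $J\Pi_0=\Pi J$. Hence $\mathsf K$ is symplectic and $\mathsf K\Pi_0=\Pi\mathsf K$.

Define
$$\Phi=\big(\rho^\dagger,\ \mathsf K|_{\ker\Pi_0}\big):H^*(Z)\oplus\ker\Pi_0\longrightarrow\mathcal H[[z]].$$
The map $G\rho^\dagger$ is the inclusion of $H^*(Z)$. The map $G\mathsf K$ restricts to a symplectic series $\Phi'$ from $\ker\Pi_0$ to $\mathcal H'$. So $\Phi$ is symplectic and $R\Phi=U(-z)\oplus\Phi'$. Proposition 9 gives
$$\Phi^\sharp\Omega=\big(U(-z)^\sharp\Lambda^Z\big)\oplus\big(\Phi'^\sharp\Lambda'\big).$$
As $n\ge1$, it follows that
$$\Theta_{g,n}(\widetilde\varphi_{i_1},\dots,\widetilde\varphi_{i_n})=(\Phi^\sharp\Omega)_{g,n}(\widetilde\varphi_{i_1},\dots,\widetilde\varphi_{i_n}).\tag{12}$$

On the right, legs carry $\rho^\dagger(\psi)\widetilde\varphi_i$. The numerator of the edge term is
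$$\eta_{\mathcal H}^{-1}-(\rho^\dagger\otimes\rho^\dagger)\eta_Z^{-1}-\big(\mathsf K(1-\Pi_0)\otimes\mathsf K(1-\Pi_0)\big)\eta_{\mathcal H}^{-1}.$$
Since $\dim\overline{\mathcal M}_{g,n}=3g-3+n$, only the coefficients covered by $(*)$ occur. The number of such factors in any term is bounded in terms of $g$ and $n$, independently of $N$. So the legs and edges together contribute an element of $\mathcal O_{O(1/N)}$.

Apply Lemma 7 at each vertex, and use the additivity of $2g_v-2+n_v$. The class (12) then has coefficients in $\mathcal O_s$, with
$$s=\frac{2g-2+n}k+O(1/N).$$
The left side of (12) does not depend on $N$. Letting $N\to\infty$ gives the degree bound of Theorem 4. Moreover, $\Theta_{g,n}(\varphi_{i_1},\dots,\varphi_{i_n})$ has coefficients in $\mathcal O\cap\mathbb Q[[q]]=\mathbb Q[q,Y]$.

It remains to treat $n=0$. The pullback of $\Theta_{g,0}$ to $\overline{\mathcal M}_{g,1}$ is $\Theta_{g,1}(\varphi_0)$, and this pullback is injective. So $\Theta_{g,0}$ has coefficients in $\mathbb Q[q,Y]$, of degree at most
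$$\frac{2g-1}k-\alpha_0<\frac{2g-1}k.$$
The degree is an integer, so it is at most $(2g-2)/k$. ∎

## References

- [BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989).
- [CCK] D. Cheong, I. Ciocan-Fontanine, B. Kim, *Orbifold quasimap theory*, Math. Ann. 363 (2015).
- [CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).
- [CGL1] H.-L. Chang, S. Guo, J. Li, *Polynomial structure of Gromov–Witten potential of quintic 3-folds*, Ann. of Math. 194 (2021).
- [CGL2] H.-L. Chang, S. Guo, J. Li, *BCOV's Feynman rule of quintic 3-folds*, arXiv:1810.00394.
- [CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, arXiv:1508.06282.
- [CGYZ] H.-L. Chang, S. Guo, L. You, H. Zhang, *Conifold gap for the quintic threefold*, arXiv:2609.13921.
- [FL] H. Fan, Y.-P. Lee, *Towards a quantum Lefschetz hyperplane theorem in all genera*, Geom. Topol. 23 (2019).
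- [FP] C. Faber, R. Pandharipande, *Hodge integrals and Gromov–Witten theory*, Invent. Math. 139 (2000).
- [G1] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
- [G2] A. Givental, *Symplectic geometry of Frobenius structures*, in *Frobenius Manifolds*, Vieweg, 2004.
- [GJR] S. Guo, F. Janda, Y. Ruan, *Structure of higher genus Gromov–Witten invariants of quintic 3-folds*, arXiv:1812.11908.
- [GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).
- [HKQ] M.-x. Huang, A. Klemm, S. Quackenbush, *Topological string theory on compact Calabi–Yau: modularity and boundary conditions*, arXiv:hep-th/0612125.
- [K] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.
- [L1] P. Lei, *Higher genus Gromov–Witten theory of one-parameter Calabi–Yau threefolds I: Polynomiality*, arXiv preprint, September 2024.
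- [L2] P. Lei, *Higher genus Gromov–Witten theory of one-parameter Calabi–Yau threefolds II: Feynman rule and anomaly equations*, arXiv:2412.06527.
- [Po] A. Popa, *The genus one Gromov–Witten invariants of Calabi–Yau complete intersections*, Trans. Amer. Math. Soc. 365 (2013).
- [PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).
- [SW] N. Sultani, R. Webb, *Some applications of abelianization in Gromov–Witten theory*, arXiv:2208.07439.
- [We] R. Webb, *Abelianization and quantum Lefschetz for orbifold quasimap I-functions*, arXiv:2109.12223.
- [YY] S. Yamaguchi, S.-T. Yau, *Topological string partition functions as polynomials*, arXiv:hep-th/0406078.
- [Zh] Y. Zhou, *Quasimap wall-crossing for GIT quotients*, Invent. Math. 227 (2022), arXiv:1911.02745.
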